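\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\calO}{\mathcal O}
\newcommand{\frakq}{\mathfrak q}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rd}{rd}

\title{Generating odd class groups with boundedly many rational primes}
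\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are infinitely many number fields in which the odd part of the class group is generated by the prime ideals above at most $10^6$ rational primes. More generally, given a number field $F$ and a prime $p$, we construct an infinite tower over $F$ of bounded root discriminant, in each layer of which inverting a bounded number of primes of $F$ leaves a class number that is a power of $p$. This settles, away from one prime, an $S$-integral form of the problem of finding infinitely many number fields of class number one. The main step is to show that a pro-$p$ group with few relations has an infinite chain of open subgroups along which every new character induces irreducibly to the whole group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

It is not known whether infinitely many number fields have class number one. The Cohen--Lenstra heuristics \cite{CL} predict that about three quarters of the real quadratic fields of prime discriminant do; see \cite{Ell} for a recent survey. A statement of this kind restricts the $\ell$-part of the class group for all primes $\ell$ together, whereas the available theorems mostly treat one prime at a time. For a fixed $\ell$, there are infinitely many imaginary quadratic fields with class number prime to $\ell$ (see \cite{KO}), and Ozaki \cite{Oza} showed that the whole $\ell$-class tower group of a number field can be prescribed. Washington \cite{Was} proved that for $\ell\neq p$ the $\ell$-part of the class number is bounded in the cyclotomic $\Z_p$-extension of an abelian field, with a bound that depends on $\ell$.

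Every ring of integers $\calO_K$ becomes principal after finitely many rational primes are inverted. By Minkowski's bound and the Chebotarev density theorem, $O(\log|D_K|)$ primes suffice, where $D_K$ is the discriminant. The class number one problem asks for infinitely many fields that need no primes at all. A natural intermediate problem is to find infinitely many fields that need only a bounded number. There are two difficulties.
\begin{enumerate}
\item The only general upper bound that is uniform in $\ell$ is the bound on the size of the class group. It allows a rank of order $\log|D_K|$, and one rational prime supplies at most $[K:\Q]$ ideals. So this bound is useful only for families of bounded root discriminant.
\item The classical families of bounded root discriminant are the towers of Golod and Shafarevich \cite{GS}. Their layers have many subfields, and the ideals above one rational prime are then far from independent in the class group (see \S\ref{ss:why}).
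\end{enumerate}
In this paper we overcome the second difficulty by choosing a special chain of subfields in a Golod--Shafarevich tower. This solves the intermediate problem for the whole class group except its $p$-part, where $p$ is any one prime chosen in advance. We know of no earlier infinite family with this property. We do not control the $p$-part, and we do not solve the class number one problem itself.

\subsection{Main results}

Let $F$ be a number field, $K/F$ a finite extension, and $S$ a finite set of primes of $F$. We write $\calO_{K,S}$ for the ring of elements of $K$ that are integral at all primes not lying over $S$. Its class group is the quotient of $\Cl(K)$ by the classes of the primes over $S$.

\begin{theorem}\label{thm:main}
Let $F$ be a number field and $p$ a prime. There are an integer $k$ and an infinite tower
\[
F=K_0\subsetneq K_1\subsetneq K_2\subsetneq\cdots
\]
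of number fields of bounded root discriminant with the following property. For every $j$, there is a set $S=\{\frakq_1,\dots,\frakq_k\}$ of primes of $F$ such that the class number of $\calO_{K_j,S}$ is a power of $p$. Moreover, among the $k$-tuples of primes of $F$ that split completely in $K_j$, those with this property have density at least $3/4$. When $F=\Q$ and $p=2$, one can take $k=10^6$.
\end{theorem}

\begin{corollary}\label{cor:main}
There are infinitely many number fields $K$ for which some integer $m\geq 1$ with at most $10^6$ prime factors makes the class number of $\calO_K[1/m]$ a power of $2$.
\end{corollary}

The tower comes from the following theorem about pro-$p$ groups. Its hypothesis is the Golod--Shafarevich inequality $r\leq d^2/4$, strengthened by a logarithmic factor.

\begin{theorem}\label{thm:group}
Let $G$ be a pro-$p$ group with finite generator rank $d\geq\max(p,200)$ and relation rank
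\[
r\leq\Big(\frac{d}{12\log_2 d}\Big)^2 .
\]
Then there is an infinite chain $G=H_0\supset H_1\supset H_2\supset\cdots$ of open subgroups such that, for every $i\geq0$,
\begin{enumerate}
\item $H_{i+1}$ is normal in $H_i$, and $H_i/H_{i+1}$ is a nontrivial elementary abelian $p$-group;
\item for every algebraically closed field $\kappa$ of characteristic different from $p$ and every nontrivial character $\chi:H_i/H_{i+1}\to\kappa^\times$, the representation $\Ind_{H_i}^G\chi$ is irreducible.
\end{enumerate}
\end{theorem}

\subsection{Methods and outline of the paper}

In \S\ref{sect:weights} we record how weighted presentations pass to subgroups. This is the weighted Schreier formula of Ershov \cite{Ers} and Ershov and Jaikin-Zapirain \cite{EJ}; we include a proof of the case that we use.

Theorem~\ref{thm:group} is proved in \S\ref{sect:group}. Given a pro-$p$ group $Q$ with few relations, we find a normal subgroup $H$ and a large space $U$ of characters of $H$ that meets each of its nontrivial translates under $Q/H$ in zero. From $U$ we build a quotient $Q'$ of $H$ that again has few relations, and we repeat. Requiring the translates to be independent costs a fixed power of the number of generators, and the Schreier formula gains a larger power.

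Theorem~\ref{thm:main} is proved in \S\ref{sect:arith}. We choose $k$ Frobenius elements at random and bound the probability that some unramified character vanishes on all their conjugates. The principle is to compare the multiplicity of each irreducible module with its dimension. It goes back to Gasch\"utz \cite{Gas}, and it was applied to profinite presentations by Lubotzky \cite{Lub} and to Galois groups with restricted ramification by Liu \cite{Liu}. Here Minkowski's bound controls the multiplicities for all $\ell$ at once, and Theorem~\ref{thm:group} shows that the dimensions are as large as possible. In \S\ref{sect:questions} we explain why irreducibility matters and state what remains open.

\subsection{Notation}

Subgroups of profinite groups are closed, and homomorphisms are continuous. Representations are finite-dimensional and factor through finite quotients. For a pro-$p$ group $H$, we write $\Phi(H)$ for the Frattini subgroup and $H^i(H)$ for $H^i(H,\F_p)$. Our commutator convention is $[a,b]=a^{-1}b^{-1}ab=a^{-1}a^b$.

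For a number field $L$, we write $G_L$ for its absolute Galois group, $h(L)$ for its class number, and $\rd(L)=|D_L|^{1/[L:\Q]}$ for its root discriminant. Densities of sets of tuples of primes are computed by counting the tuples whose entries have norm at most $X$ and letting $X\to\infty$.

\section{Weighted presentations}\label{sect:weights}

In this section we set up degree functions on free pro-$p$ groups and restrict them to subgroups that contain the Frattini subgroup.

Let $\calF$ be the free pro-$p$ group on a finite set $X$, and let $w:X\to\Z_{\geq1}$ be a function. We call $(X,w)$ a \emph{weighted basis}. The Magnus isomorphism $x\mapsto1+\xi_x$ identifies $\F_p[[\calF]]$ with the ring of power series in noncommuting variables $\xi_x$. Give $\xi_x$ the weight $w(x)$. For $f\in\calF$, let $\deg f$ be the least weight of a monomial occurring in $f-1$, with $\deg1=\infty$. The following facts are immediate from the definition.
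\begin{itemize}
\item For each $m$, the elements of degree greater than $m$ form an open normal subgroup.
\item $\deg[f,g]\geq\deg f+\deg g$.
\item If the exponent sum of $x$ in $f$ is nonzero modulo $p$, then $\deg f\leq w(x)$.
\end{itemize}
When all weights are $1$, we call $\deg$ the \emph{standard degree}. It is the order of $f-1$ with respect to the augmentation ideal, so it does not depend on the basis. For the standard degree, $\deg f\geq2$ if and only if $f\in\Phi(\calF)$. For $0<\tau<1$ we put $\tau^\infty=0$.

\begin{lemma}\label{lem:index-p}
Let $(X,w)$ be a weighted basis of $\calF$, let $x\in X$, and let $\calE$ be the kernel of the exponent sum of $x$ modulo $p$. For $f\in\calE$, put $f_0=f$ and $f_{i+1}=[f_i,x]$.
\begin{enumerate}
\item The set $X'=\{x^p\}\cup\{y_i: y\in X\setminus\{x\},\ 0\leq i<p\}$ is a basis of $\calE$. With the weights $w(x^p)=pw(x)$ and $w(y_i)=w(y)+iw(x)$, its degree function is the restriction of the degree function of $\calF$.
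\item If $R\subset\calE$, then the normal closure of $R$ in $\calF$ equals the normal closure in $\calE$ of $\{f_i:f\in R,\ 0\leq i<p\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f_i^x=f_if_{i+1}$, induction on $i$ gives
\begin{equation}\label{eq:same-group}
\langle f_0,\dots,f_i\rangle=\langle f,f^x,\dots,f^{x^i}\rangle .
\end{equation}
The elements $1,x,\dots,x^{p-1}$ represent the cosets of $\calE$, so this proves (2). By Schreier's theorem, $\calE$ is free on $x^p$ and the $y^{x^i}$ with $y\neq x$ and $0\leq i<p$. By \eqref{eq:same-group}, the set $X'$ generates $\calE$. It has the same size as this basis, so it is a basis too.

It remains to compare degrees. Write $\xi=\xi_x$, and write $\eta=\xi_y$ for $y\neq x$. We have $x^p-1=\xi^p$. The part of lowest weight of $y_i-1$ is $\eta_i$, where $\eta_0=\eta$ and $\eta_{i+1}=\eta_i\xi-\xi\eta_i$. Order the monomials of each fixed weight lexicographically, with $\xi$ as the largest letter. The largest monomial of $\eta_i$ is $\xi^i\eta$, with coefficient $\pm1$.

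No one of the words $\xi^p$ and $\xi^i\xi_y$ (for $y\neq x$ and $0\leq i<p$) is an initial segment of another. Hence distinct sequences of these words have distinct concatenations. It follows that the lowest parts of distinct monomials in the elements $x'-1$, $x'\in X'$, have distinct largest monomials, and so are linearly independent. Therefore an element of $\F_p[[\calE]]$ has the same least weight in the new variables as in the old ones.
\end{proof}

For $a\geq0$, define $P_a(t)=(1+t+\dots+t^{p-1})^a$.

\begin{lemma}\label{lem:schreier}
Let $\calF$ be free of rank $d$, with the standard degree, and let $\calE\supset\Phi(\calF)$ be a subgroup of index $p^a$. Then $\calE$ has a weighted basis $(Y,w)$ whose degree function is the restriction of $\deg$, and
\[
\sum_{y\in Y}t^{w(y)}=1+(dt-1)P_a(t).
\]
For every finite set $R\subset\Phi(\calF)$, there is a finite set $R'\subset\calE$ whose normal closure in $\calE$ is the normal closure of $R$ in $\calF$, and such that
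\[
\sum_{f\in R'}\tau^{\deg f}\leq P_a(\tau)\sum_{f\in R}\tau^{\deg f}\qquad\text{for }0<\tau<1 .
\]
\end{lemma}

\begin{proof}
Choose a basis $x_1,\dots,x_d$ of $\calF$ such that $\calE$ is the common kernel of the exponent sums of $x_1,\dots,x_a$ modulo $p$. Apply Lemma~\ref{lem:index-p} with $x=x_1,\dots,x_a$ in turn. After $i$ steps the basis consists of $x_{i+1},\dots,x_d$ and of elements of $\Phi(\calF)$, so after $a$ steps we reach $\calE$.

If $Z(t)$ is the generating polynomial of the weights before a step, then after the step it is $t^p+(Z(t)-t)P_1(t)$. Thus each step multiplies $Z(t)-1$ by $P_1(t)$. Since $\deg f_i\geq\deg f+i$, each step multiplies the sum over the relators by at most $P_1(\tau)$.
\end{proof}

\section{Proof of the irreducibility result: Theorem~\ref{thm:group}}\label{sect:group}

In this section we prove Theorem~\ref{thm:group} by iterating one construction. We state the construction and deduce the theorem in \S\ref{ss:sparse}, and we carry the construction out in \S\ref{ss:step}.

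\subsection{Sparse groups}\label{ss:sparse}

\begin{definition}
A pro-$p$ group $Q$ is \emph{sparse} if it is the quotient of a free pro-$p$ group $\calF$ of finite rank $d\geq\max(p,200)$ by the normal closure of a finite set $R\subset\Phi(\calF)$, and there is a real number $0<\tau\leq1/2$ such that
\begin{equation}\label{eq:sparse}
\sum_{f\in R}\tau^{\deg f}\leq1\qquad\text{and}\qquad d\tau\geq12\log_2d .
\end{equation}
Here $\deg$ is the standard degree.
\end{definition}

\begin{proposition}\label{prop:step}
Let $Q$ be sparse. There are a subgroup $H$ with $\Phi(Q)\subset H\subsetneq Q$, a sparse group $Q'$, and a surjection $H\to Q'$ such that the image $U$ of $H^1(Q')$ in $H^1(H)$ satisfies
\begin{equation}\label{eq:independent}
U\cap gU=0\qquad\text{for all }g\in Q\setminus H .
\end{equation}
\end{proposition}

\begin{lemma}\label{lem:induce}
In the situation of Proposition~\ref{prop:step}, let $\kappa$ be an algebraically closed field of characteristic different from $p$. Let $\theta$ be a nontrivial irreducible representation of $Q'$ over $\kappa$, viewed as a representation of $H$. Then $\Ind_H^Q\theta$ is irreducible and nontrivial.
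\end{lemma}

\begin{proof}
Let $J=\ker(H\to Q')$, and let $g\in Q\setminus H$. A homomorphism $H\to\F_p$ that kills both $J$ and $gJg^{-1}$ lies in $U\cap gU$, so it is zero. As $H$ is a pro-$p$ group, this forces $H=J\cdot gJg^{-1}$. If $\theta$ were isomorphic to its conjugate by $g$, it would be trivial on both factors, and hence trivial. So the conjugates of $\theta$ under $Q/H$ are pairwise nonisomorphic, and $\Ind_H^Q\theta$ is irreducible by Mackey's criterion. It is nontrivial because its dimension is greater than one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}, assuming Proposition~\ref{prop:step}]
The relators in a minimal presentation of $G$ have degree at least $2$. The number $\tau=12(\log_2d)/d$ is at most $1/2$ since $d\geq200$, and $r\tau^2\leq1$ by hypothesis. So $G$ is sparse.

Put $H_0=Q_0=G$. Suppose that we have an open subgroup $H_i$ and a surjection from $H_i$ onto a sparse group $Q_i$. Apply Proposition~\ref{prop:step} to $Q_i$, obtaining $H$ and $Q'$. Let $H_{i+1}$ be the preimage of $H$ in $H_i$, and put $Q_{i+1}=Q'$. Then $H_i/H_{i+1}\simeq Q_i/H$, which proves (1).

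By Lemma~\ref{lem:induce}, induction from $H_{i+1}$ to $H_i$ takes nontrivial irreducible representations of $Q_{i+1}$ to nontrivial irreducible representations of $Q_i$. A nontrivial character of $H_i/H_{i+1}$ is a nontrivial irreducible representation of $Q_i$. Inducing it successively to $H_{i-1},\dots,H_0$ proves (2).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}\label{ss:step}

Fix $\calF$, $R$, $d$ and $\tau$ as in the definition of a sparse group, and put $P=P_d(\tau)$. Since $1+\tau\geq2^\tau$ for $0\leq\tau\leq1$, condition \eqref{eq:sparse} gives
\begin{equation}\label{eq:P}
P\geq(1+\tau)^d\geq2^{d\tau}\geq d^{12}.
\end{equation}
For $m\geq1$, let $Q_{>m}$ be the image in $Q$ of the set of elements of $\calF$ of degree greater than $m$. It is a normal subgroup of $Q$ contained in $\Phi(Q)$. For a subgroup $H$ with $\Phi(Q)\subset H\subset Q$, define
\[
V_m(H)=H^1(H/Q_{>m})\subset H^1(H).
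\]
The elementary abelian group $Q/H$ acts on $V_m(H)$.

We first show that one of the spaces $V_m(\Phi(Q))$ is large.

\begin{lemma}\label{lem:many}
There is an integer $m\geq1$ such that $B:=\dim V_m(\Phi(Q))$ satisfies
\[
\tau^{-m}P/d^2\leq B\leq2^{d^2}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:schreier} to $\calE=\Phi(\calF)$, obtaining $Y$ and $R'$. Let $a_m$ be the number of elements of $Y$ of weight at most $m$, let $b_m$ be the number of elements of $R'$ of degree at most $m$, and put $e_m=a_m-b_m$.

The homomorphisms $\calE\to\F_p$ that kill every $y\in Y$ with $w(y)>m$ form a space of dimension $a_m$. Each of them kills all elements of degree greater than $m$. So killing $R'$ imposes at most $b_m$ linear conditions on this space, and therefore $\dim V_m(\Phi(Q))\geq e_m$.

By Lemma~\ref{lem:schreier} and \eqref{eq:sparse},
\begin{equation}\label{eq:sum}
\sum_{m\geq1}e_m\tau^m=\frac1{1-\tau}\Big(\sum_{y\in Y}\tau^{w(y)}-\sum_{f\in R'}\tau^{\deg f}\Big)\geq(d\tau-2)P\geq P .
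\end{equation}
All weights in $Y$ are at most $m_0=(p-1)d+1$, so $e_m\leq e_{m_0}$ for $m\geq m_0$. Suppose that $e_m\tau^m<P/(m_0+1)$ for all $m\leq m_0$. Since $\tau\leq1/2$, the terms with $m\geq m_0$ then have sum less than $2P/(m_0+1)$. The whole sum is then less than $P$, contradicting \eqref{eq:sum}. As $m_0+1\leq pd\leq d^2$, we obtain the lower bound for some $m$.

For the upper bound, $B\leq|Y|\leq dp^d\leq d^{d+1}\leq2^{d^2}$.
\end{proof}

Fix such an $m$, and put $\rho=B/(2d)$. By \eqref{eq:P} we have $B\geq 2d^{10}$, and so $\rho\geq d^9$. Next we enlarge $\Phi(Q)$ until every element outside the subgroup moves many characters.

\begin{lemma}\label{lem:gap}
There is a subgroup $H$ with $\Phi(Q)\subset H\subsetneq Q$ such that, for every $g\in Q\setminus H$, the operator $g-1$ on $V_m(H)$ has rank greater than $\rho$.
\end{lemma}

\begin{proof}
For $\Phi(Q)\subset H\subset Q$, write $[H:\Phi(Q)]=p^{i(H)}$, so that $0\leq i(H)\leq d$. Choose $H$ maximal among the subgroups that satisfy
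\[
\dim V_m(H)\geq B-i(H)\rho .
\]
This is possible because $\Phi(Q)$ is such a subgroup. We have $\dim V_m(H)\geq B/2>d=\dim V_m(Q)$, so $H\neq Q$.

Let $g\in Q\setminus H$ and $H'=\langle H,g\rangle$. Then $H'/H$ is cyclic of order $p$, and the maximality of $H$ gives
\[
\dim V_m(H')<B-(i(H)+1)\rho\leq\dim V_m(H)-\rho .
\]
In the inflation--restriction sequence
\[
0\longrightarrow H^1(H'/H)\longrightarrow V_m(H')\longrightarrow V_m(H)^{\langle g\rangle}\longrightarrow H^2(H'/H),
\]
the groups $H^1(H'/H)$ and $H^2(H'/H)$ both have dimension one. So the kernel of $g-1$ on $V_m(H)$ has dimension at most $\dim V_m(H')$, and the lemma follows.
\end{proof}

Fix such an $H$, and put $d'=\lceil\rho/4\rceil$.

\begin{lemma}\label{lem:subspace}
There is a subspace $U\subset V_m(H)$ of dimension $d'$ that satisfies \eqref{eq:independent}.
\end{lemma}

\begin{proof}
Let $g$ be a nontrivial element of $Q/H$, and let $(\alpha,\beta)\in\F_p^2$ be nonzero. If $\alpha+\beta\neq0$, then $\alpha+\beta g$ is invertible on $V_m(H)$, because $g-1$ is nilpotent. Otherwise it is a nonzero multiple of $g-1$. In both cases its rank is greater than $\rho$.

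We build $U$ one vector at a time, starting from zero. Suppose that $U$ satisfies \eqref{eq:independent} and has dimension $u<\rho/4$. For a uniformly random $v\in V_m(H)$, the probability that $(\alpha+\beta g)v$ lies in $U+gU$ is at most $p^{2u-\rho}<p^{-\rho/2}$. There are fewer than $p^{d+2}$ triples $(g,\alpha,\beta)$, and $\rho/2>d+2$. So some $v$ avoids all these events. For this $v$ and every $g\neq1$, the space $U+gU+\F_pv+\F_pgv$ has dimension $2u+2$. Hence $U+\F_pv$ has dimension $u+1$ and satisfies \eqref{eq:independent}.
\end{proof}

It remains to realize $U$ as the space of characters of a sparse quotient of $H$. Let $\calE$ be the preimage of $H$ in $\calF$, and let $Y$ and $R'$ now be given by Lemma~\ref{lem:schreier} for this $\calE$. Then $H$ is the quotient of $\calE$ by the normal closure of $R'$, and
\begin{equation}\label{eq:mass}
\sum_{f\in R'}\tau^{\deg f}\leq P .
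\end{equation}
Let $\chi_1,\dots,\chi_{d'}$ be a basis of $U$, viewed as homomorphisms $\calE\to\F_p$. Let $\calF'$ be the free pro-$p$ group on $z_1,\dots,z_{d'}$, with its standard degree. Define $\varphi:\calE\to\calF'$ on the basis $Y$ by
\[
\varphi(y)=z_1^{\chi_1(y)}\cdots z_{d'}^{\chi_{d'}(y)},
\]
where the exponents are represented in $\{0,\dots,p-1\}$.

For every $f\in\calE$, the exponent sum of $z_i$ in $\varphi(f)$ is $\chi_i(f)$ modulo $p$. The $\chi_i$ are linearly independent, so $\varphi$ is surjective modulo $\Phi(\calF')$, and hence surjective. The $\chi_i$ kill $R'$, so $\varphi(R')\subset\Phi(\calF')$. Let $Q'$ be the quotient of $\calF'$ by the normal closure of $\varphi(R')$. Then $\varphi$ induces a surjection $H\to Q'$, and the image of $H^1(Q')$ in $H^1(H)$ is $U$.

We check that $Q'$ is sparse. Since $U\subset V_m(H)$, we have $\varphi(y)=1$ whenever $w(y)>m$. A monomial of weight $n$ in variables of weight at most $m$ has length at least $n/m$. Therefore
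\[
\deg\varphi(f)\geq\max\Big(2,\frac{\deg f}{m}\Big)\qquad\text{for }f\in R'.
\]
Put $\tau'=\tau^mP^{-1/2}\leq1/2$. By \eqref{eq:mass},
\[
\sum_{f\in R'}(\tau')^{\deg\varphi(f)}\leq P^{-1}\sum_{f\in R'}\tau^{m\deg\varphi(f)}\leq P^{-1}\sum_{f\in R'}\tau^{\deg f}\leq1 .
\]
We have $d\leq d'\leq B$. By Lemma~\ref{lem:many}, \eqref{eq:P} and $d\geq200$,
\[
d'\tau'\geq\frac{B}{8d}\,\tau^mP^{-1/2}\geq\frac{P^{1/2}}{8d^3}\geq\frac{d^3}{8}\geq12d^2\geq12\log_2d' .
\]
So $Q'$ is sparse. This proves Proposition~\ref{prop:step}, and with it Theorem~\ref{thm:group}. \qed

\section{Proof of the generation result: Theorem~\ref{thm:main}}\label{sect:arith}

In this section we construct the tower in \S\ref{ss:tower}, study its unramified characters in \S\ref{ss:characters}, and choose the primes in \S\ref{ss:primes}.

\subsection{The tower}\label{ss:tower}

We use the following classical result of Shafarevich and Koch; see \cite[Chapter~11]{Koch} or \cite[\S10.7]{NSW}.

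\begin{theorem}\label{thm:koch}
Let $T$ be a set of $d$ primes congruent to $1$ modulo $p$, and let $\Omega$ be the maximal pro-$p$ extension of $\Q$ that is unramified outside $T\cup\{\infty\}$. Then $\Gal(\Omega/\Q)$ has generator rank $d$ and relation rank at most $d$.
\end{theorem}

Take $d=\max(p,2^{15})$, and choose $T$ to consist of primes that are unramified in $F$. The field $\Omega\cap F$ is unramified at every finite prime, so it equals $\Q$. Hence
\[
G:=\Gal(\Omega F/F)\simeq\Gal(\Omega/\Q).
\]
For $d\geq2^{15}$ we have $d\geq144(\log_2d)^2$, so Theorem~\ref{thm:group} applies to $G$. Let $(H_i)$ be the resulting chain, let $K_i$ be the fixed field of $H_i$, and put $n_i=[K_i:F]$. The $n_i$ are strictly increasing. By Schreier's formula, $H_i$ is generated by at most $dn_i$ elements, so
\begin{equation}\label{eq:step-degree}
[K_{i+1}:K_i]\leq p^{dn_i}.
\end{equation}

\begin{lemma}\label{lem:size}
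Let $\delta=\rd(F)\prod_{q\in T}q$. Every finite extension $L$ of $F$ in $\Omega F$ satisfies $\rd(L)\leq\delta$ and $h(L)\leq(2\delta)^{[L:\Q]}$.
\end{lemma}

\begin{proof}
We have $L=L_0F$ with $L_0\subset\Omega$. The field $L_0$ is tamely ramified, and only at primes of $T$, so $\rd(L_0)\leq\prod_{q\in T}q$. The root discriminant of a compositum is at most the product of the root discriminants, which gives the first claim.

By Minkowski's bound, every ideal class contains an integral ideal of norm at most $|D_L|^{1/2}$. The number of such ideals is at most $|D_L|\zeta_L(2)\leq(\delta\,\zeta(2))^{[L:\Q]}$, and $\zeta(2)<2$.
\end{proof}

\subsection{Unramified characters}\label{ss:characters}

Fix $j$. For $0\leq i<j$, let $\calL_i$ be the set of fields $L$ with $K_i\subset L\subset K_{i+1}$ and $[L:K_i]=p$. Each such $L$ is cyclic over $K_i$. For $L\in\calL_i$ and a prime $\ell\neq p$, define
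\[
\Psi(L,\ell)=\Big\{\psi\in\Hom(G_L,\F_\ell)\ \Big|\ \psi\neq0,\ \psi\text{ is everywhere unramified},\ \sum_{s\in\Gal(L/K_i)}s\psi=0\Big\}.
\]
Let $\Psi(F,\ell)$ be the set of all nonzero everywhere unramified homomorphisms $G_F\to\F_\ell$. By class field theory, the elements of these sets correspond to characters of prime order of a class group. So, for $L=F$ and for $L\in\calL_i$,
\begin{equation}\label{eq:count}
\sum_{\ell\neq p}\#\Psi(L,\ell)\leq h(L).
\end{equation}

These characters detect the prime-to-$p$ part of every $S$-class group of $K_j$.

\begin{lemma}\label{lem:detect}
Let $S$ be a finite set of primes of $F$, and suppose that a prime $\ell\neq p$ divides the class number of $\calO_{K_j,S}$. Then there are a field $L\in\{F\}\cup\calL_0\cup\dots\cup\calL_{j-1}$ and an element $\psi\in\Psi(L,\ell)$ that vanishes on all decomposition groups above $S$.
\end{lemma}

\begin{proof}
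For a finite extension $E/F$, let $A(E)$ be the space of everywhere unramified homomorphisms $G_E\to\F_\ell$ that vanish on the decomposition groups above $S$. Class field theory identifies $A(E)$ with $\Hom(\Cl(\calO_{E,S}),\F_\ell)$.

If $E'/E$ is Galois of $p$-power degree, then restriction identifies $A(E)$ with $A(E')^{\Gal(E'/E)}$. Indeed, the corresponding statement for the full spaces of homomorphisms follows from inflation--restriction, as $\ell\neq p$. The local conditions match because a homomorphism to $\F_\ell$ that vanishes on a subgroup of $p$-power index in an inertia or decomposition group vanishes on that whole group.

By assumption $A(K_j)\neq0$. If $A(F)\neq0$, we take $L=F$. Otherwise there is an $i<j$ with $A(K_i)=0$ and $A(K_{i+1})\neq0$. Choose a simple $\F_\ell[\Gal(K_{i+1}/K_i)]$-submodule of $A(K_{i+1})$. It is nontrivial, since $A(K_i)=0$. An abelian group acts on a simple module through a cyclic quotient, so the kernel of the action has index $p$. The fixed field $L$ of this kernel lies in $\calL_i$, and $A(L)\neq0$. For a nonzero $\psi\in A(L)$, the sum $\sum_ss\psi$ lies in $A(L)^{\Gal(L/K_i)}=A(K_i)=0$. Thus $\psi\in\Psi(L,\ell)$.
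\end{proof}

Let $\widetilde K\subset\Omega F$ be the Galois closure of $K_j/F$. Let $M$ be a finite Galois extension of $F$ that contains $\widetilde K$ and the Hilbert class field of $K_j$, and put $N=\Gal(M/\widetilde K)$. Every $\psi\in\Psi(L,\ell)$ factors through $\Gal(M/L)$, which contains $N$. Define
\[
N_\psi=\{g\in N\mid\psi(xgx^{-1})=0\text{ for all }x\in\Gal(M/F)\}.
\]
This is a normal subgroup of $\Gal(M/F)$. The next lemma is the only place where we use the irreducibility in Theorem~\ref{thm:group}.

\begin{lemma}\label{lem:index}
If $\psi\in\Psi(F,\ell)$, then $[N:N_\psi]\geq\ell$. If $L\in\calL_i$ and $\psi\in\Psi(L,\ell)$, then $[N:N_\psi]\geq\ell^{n_i}$.
\end{lemma}

\begin{proof}
The index of $N$ in $\Gal(M/F)$ is a power of $p$, so $\psi|_N\neq0$. This proves the first claim.

For the second, $G$ acts on $\Hom(N,\F_\ell)$ through its quotient $\Gal(\widetilde K/F)$. Let $W$ be the submodule generated by $\psi|_N$. Then $N_\psi$ is the common kernel of the elements of $W$, so $[N:N_\psi]=\ell^{\dim W}$.

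The vector $\psi|_N$ is fixed by $\Gal(\Omega F/L)$ and killed by the sum of the elements of $\Gal(L/K_i)$. So the $H_i$-module that it generates is a nonzero $\Gal(L/K_i)$-module with no trivial constituent. Consequently $W\otimes\overline\F_\ell$ contains a line on which $H_i$ acts by a nontrivial character $\chi$ of $H_i/H_{i+1}$. Frobenius reciprocity gives a nonzero $G$-equivariant map
\[
\Ind_{H_i}^G\chi\longrightarrow W\otimes\overline\F_\ell .
\]
The source is irreducible by Theorem~\ref{thm:group}, so the map is injective. Hence $\dim W\geq[G:H_i]=n_i$.
\end{proof}

\subsection{Choosing the primes}\label{ss:primes}

Let $\ell_0$ be the smallest prime different from $p$. Put
\[
C=p^d(2\delta)^{p[F:\Q]},
\]
and let $k$ be any integer with $\ell_0^k\geq10C$. Note that $k$ does not depend on $j$.

Call a tuple $(g_1,\dots,g_k)\in N^k$ \emph{bad} if it lies in $N_\psi^k$ for some $\psi$ in one of the sets $\Psi(L,\ell)$, and \emph{good} otherwise. By \eqref{eq:step-degree}, we have $\#\calL_i\leq p^{dn_i}$. By Lemma~\ref{lem:size}, we have $h(L)\leq(2\delta)^{p[F:\Q]n_i}$ for $L\in\calL_i$, and $h(F)\leq C$. Together with \eqref{eq:count} and Lemma~\ref{lem:index}, this shows that the proportion of bad tuples is at most
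\[
h(F)\ell_0^{-k}+\sum_{i=0}^{j-1}\sum_{L\in\calL_i}h(L)\,\ell_0^{-kn_i}
\leq\frac1{10}+\sum_{i=0}^{j-1}\big(C\ell_0^{-k}\big)^{n_i}
\leq\frac1{10}+\sum_{n\geq1}10^{-n}<\frac14 .
\]

A prime of $F$ that is unramified in $M$ splits completely in $K_j$ if and only if its Frobenius class in $\Gal(M/F)$ lies in $N$. Each $N_\psi$ is normal, so whether a tuple is good depends only on the conjugacy classes of its entries. By the Chebotarev density theorem, among the $k$-tuples of primes that split completely in $K_j$, those whose Frobenius elements form a good tuple have density greater than $3/4$.

Let $(\frakq_1,\dots,\frakq_k)$ be such a tuple, with Frobenius elements $g_1,\dots,g_k$, and let $S=\{\frakq_1,\dots,\frakq_k\}$. Let $\psi$ belong to one of the sets $\Psi(L,\ell)$. Since the tuple is good, there are an index $a$ and an element $x\in\Gal(M/F)$ with $\psi(xg_ax^{-1})\neq0$. The element $xg_ax^{-1}$ lies in $N\subset\Gal(M/L)$, and it lies in a decomposition group above $\frakq_a$. So $\psi$ does not vanish on all decomposition groups above $S$. By Lemma~\ref{lem:detect}, no prime $\ell\neq p$ divides the class number of $\calO_{K_j,S}$. The root discriminants of the $K_j$ are bounded by Lemma~\ref{lem:size}.

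Finally, let $F=\Q$ and $p=2$, so that $d=2^{15}$ and $\ell_0=3$. There are more than $2^{15}$ odd primes below $10^6$, so we may choose $T$ with $\delta\leq10^{6d}$. Then
\[
10C\leq40\cdot2^d\cdot10^{12d}<10^{410000}<3^{10^6},
\]
and $k=10^6$ is admissible. This completes the proof of Theorem~\ref{thm:main}. Corollary~\ref{cor:main} follows by taking $K=K_j$ and letting $m$ be the product of the primes in $S$. \qed

\section{Comparison with other families and remaining questions}\label{sect:questions}

\subsection{The role of irreducibility}\label{ss:why}

Let $F\subset L\subset K$ with $L/F$ cyclic of degree $e$. Let $\ell\equiv1\pmod e$ be a prime that does not divide $[K:F]$. Suppose that $\#S=k$ and that the class number of $\calO_{K,S}$ is prime to $\ell$. The norm map is surjective on $\ell$-class groups, so $\Cl(L)\otimes\F_\ell$ is generated by $k$ elements as a $\Gal(L/F)$-module. In particular, each of its eigenspaces has dimension at most $k$.

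Even when the root discriminant is bounded, the size of $\Cl(L)$ only bounds these dimensions by $O(e/\log\ell)$. So the argument of \S\ref{sect:arith} does not apply to an arbitrary chain of fields in a class field tower. The same issue arises in the cyclotomic $\Z_p$-extension of $\Q$. There Washington's theorem bounds the eigenspaces for each fixed $\ell$, but a bounded $k$ would require a bound that is uniform in $\ell$.

\subsection{What is not proved}

Theorem~\ref{thm:main} falls short of producing principal ideal domains. For $\ell=p$, an unramified character can be trivial on $N$, or can generate a very small module there, and the proofs of Lemmas~\ref{lem:detect} and~\ref{lem:index} both break down. Also, the set $S$ depends on $j$, because we apply the Chebotarev density theorem separately at each level. We therefore leave open the following questions, the second of which is stronger than the first.

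\begin{question}
Is there an integer $k$ such that, for infinitely many number fields $K$, the ring $\calO_K[1/m]$ is principal for some $m$ with at most $k$ prime factors?
\end{question}

\begin{question}
Is there a single integer $m\geq1$ such that $\calO_K[1/m]$ is principal for infinitely many number fields $K$?
\end{question}

\end{document}
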